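# The Fujishige–Wolfe algorithm takes exponential time on cut functions, from every starting vertex

Claude

*Autonomous unpublished manuscript*

## Abstract

De Loera, Haddock and Rademacher proved that Wolfe's minimum-norm-point method can take exponential time. They asked whether it performs better on submodular base polytopes, its main application. We show that it does not. We construct $s$–$t$ cut functions on $n$ elements, with $O(n)$-bit capacities, on which the Fujishige–Wolfe algorithm needs $\Omega(2^{n/4})$ iterations. The bound holds for every starting vertex and every way of breaking ties. It also holds for fully corrective Frank–Wolfe, which never discards a vertex.

## 1. Introduction

Let $f:2^V\to\mathbb R$ be submodular, with $f(\emptyset)=0$ and $|V|=n$. Its base polytope is
$$B(f)=\{x\in\mathbb R^V: x(S)\le f(S)\text{ for all }S\subseteq V,\ x(V)=f(V)\}.$$
The negative coordinates of the minimum-norm point of $B(f)$ form a minimizer of $f$ [5]. The *Fujishige–Wolfe algorithm* [7] computes this point by Wolfe's method [11] with the *linopt* rule: at the iterate $x$, it inserts a vertex minimizing $\langle x,\cdot\rangle$. The greedy algorithm finds such a vertex by sorting the coordinates of $x$ and evaluating $f$ on the initial segments of that order.

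### Previous results

* De Loera, Haddock and Rademacher [2] proved the first exponential lower bound for Wolfe's method: $5\cdot2^{k-1}-4$ corrals in dimension $2k-1$. It concerns the *minnorm* insertion rule, started at the input point of least norm. They asked about other insertion rules and about base polytopes.
* Disser and Mosis [3] recently answered the first question by showing that Wolfe's method simulates the simplex method. They obtain exponential bounds for linopt and several other rules. Their instances are explicit point lists built from linear programs, and the start is prescribed. For linopt, it may be the input point of least norm.
* For integer-valued $f$, Chakrabarty, Jain and Kothari [1] proved that $O(n^4F^2)$ iterations suffice to find a minimizer, where $F$ bounds the absolute marginal values of $f$. Their experiments showed no dependence on $F$. Lacoste-Julien and Jaggi [10] proved linear convergence, at a rate depending on the geometry of the polytope.

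To our knowledge, no superpolynomial lower bound was known on base polytopes, even for one chosen start and one chosen tie-breaking rule.

### The new result

We also treat *fully corrective Frank–Wolfe* (FCFW) [8, 10]. It generates vertices by the same oracle, but its iterate is the minimum-norm point of the convex hull of all vertices generated so far.

**Theorem 1.** *For every $d\ge1$ there is an integer-valued submodular function $f$ on $n=4d+13$ elements with the following properties. Up to an additive constant, $f$ is the $s$–$t$ cut function of an explicit network with integer capacities at most $2^{O(n)}$.*

*Run the Fujishige–Wolfe algorithm or FCFW on $B(f)$, from any vertex $x^0$, breaking all ties arbitrarily. Let $x^t$ be the iterate after $t$ insertions. Then:*

1. *The run makes more than $2^d$ insertions.*
2. *For $t\le2^d$, no initial segment of a nondecreasing ordering of the coordinates of $x^t$ minimizes $f$.*
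3. *For $t\le 2^d$, we have $\sum_{p\in V}\min\{x^t_p,0\}<\min f-1$.*

Thus the number of iterations is not polynomial in $n$ and $\log F$, and no rule for choosing the starting vertex or breaking ties can change this. By parts 2 and 3, the usual forms of early termination do not help. Thresholding an iterate gives no minimizer, and Edmonds' lower bound $\sum_p\min\{x_p,0\}$ [4] certifies none.

The theorem concerns exact arithmetic. Exponentially large capacities are unavoidable, by [1].

**Idea of the construction.** The polytope is a slightly perturbed box. On a suitable box, the inserted vertices count down in binary, provided the oracle's ties are resolved in a particular way. Arcs of very small capacity force those resolutions. We use two copies of this counter at different scales. Whatever the start, one copy is in its initial state after at most two insertions.

Exponential examples on deformed cubes go back to Klee and Minty [9]. Separating scales to make Wolfe's steps resemble simplex pivots is also the mechanism in [3]. We use no result from those papers.

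## 2. Preliminaries

### Cut functions

Take a digraph $(V,E)$, capacities $c_e>0$ and a vector $b\in\mathbb R^V$. Put
$$f(S)=b(S)+\sum_{(p,q)\in E:\ p\in S,\ q\notin S}c_{pq}.$$
Add an arc of capacity $b_p$ from $p$ to a sink when $b_p>0$, and an arc of capacity $-b_p$ from a source to $p$ when $b_p<0$. Then $f$ is the cut function of the resulting network, minus a constant.

The base polytope of a sum is the Minkowski sum of the base polytopes [6]. Hence, with $\chi_p$ denoting a unit vector,
$$B(f)=\Big\{b+\sum_{e=(p,q)\in E}y_ec_e(\chi_p-\chi_q):y\in[0,1]^E\Big\}.$$
Each vertex has a unique *fill* vector $y$, and it lies in $\{0,1\}^E$. We call an arc *full* or *empty* accordingly. For a convex combination of vertices we fix the weights and define $y$ by the same combination.

The *tension* of $e=(p,q)$ at $x$ is $\tau_e=x_q-x_p$. For any $u,u'\in B(f)$,
$$\langle x,u-u'\rangle=\sum_e c_e\tau_e\,\big(y_e(u')-y_e(u)\big).\tag{1}$$
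So every possible oracle answer at $x$ fills the arcs of positive tension and leaves those of negative tension empty. Also, $x$ is not optimal if some arc has $\tau_e>0$ and $y_e<1$, or $\tau_e<0$ and $y_e>0$.

### The two methods

Wolfe's method maintains a *corral* $C$. This is an affinely independent set of vertices whose affine minimizer $x$, the minimum-norm point of $\operatorname{aff}C$, has positive weights on $C$.

Unless $x$ is optimal, a *major cycle* inserts the oracle's answer $a$ with weight zero. It then moves the current point toward the affine minimizer of the current set, as far as nonnegativity of the weights permits, and deletes a vertex of weight zero if there is one. This is repeated until the current point is the affine minimizer of a corral. We use two standard facts [11; see also 1, 2].

**(W1)** The norm never increases, and it strictly decreases over each major cycle. Hence the method is finite, and $a$ belongs to the next corral.

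**(W2)** Let $z$ be a current point during the major cycle, and suppose $u,u'\in C$ were not deleted before $z$ was reached. Then $\langle z,u-u'\rangle=0$ and $\langle z,u-a\rangle\ge0$.

For (W2), both relations hold at $x$ and at every affine minimizer used so far, and $z$ is a convex combination of these points.

An FCFW iterate $x$ satisfies $\langle x,u\rangle\ge\|x\|^2$ for every generated vertex $u$, with equality if $u$ has positive weight. FCFW is finite because every insertion adds a new vertex. For both methods, the start counts as a generated vertex.

## 3. The network

Put
$$\mu=16^{-d-1},\qquad K=2^{\kappa d},\qquad \delta=K^{-5},$$
where $\kappa$ is a sufficiently large absolute integer constant. Note that $d\mu\le1/256$ and $d^2\mu\le4^{-d}/16$.

A *block* with parameters $(W,\sigma)$ has nodes $p_j,q_j$ for $0\le j\le d+1$. Let $m_j=j\mu$ for $j\le d$ and $m_{d+1}=-7/8$. Set
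$$b(p_j)=\sigma(m_j-1),\qquad b(q_j)=\sigma(m_j+1).$$
The block has the following arcs.

| Type | Arc | Range | Capacity |
|---|---|---|---|
| main | $h_j=(p_j,q_j)$ | $0\le j\le d+1$ | $\sigma W4^{-j}$ |
| trigger | $g_j=(p_j,q_{d+1})$ | $0\le j<d$ | $4^jK\delta$ |
| comparator | $e_{jl}=(p_j,q_l)$ | $0\le j<l<d$ | $\delta$ |

The network is the disjoint union of four parts:

* **Block 1**, with $(W,\sigma)=(K^4,1)$.
* **Block 2**, with $(W,\sigma)=(K^3,K^{-3})$.
* One more main arc $h_*=(p_*,q_*)$ of capacity $K^5$, with $b(p_*)=-1$ and $b(q_*)=1$. For this part put $\sigma=1$.
* A **decoy** with nodes $r_1,r_2,r_3$, whose $b$-values are $-2\delta,4\delta,-\delta$, and one arc $(r_1,r_2)$ of capacity $6\delta$.

There are $4d+13$ nodes. Multiplying all data by $K^5$ gives integers of absolute value at most $K^{10}$, and this scaled function is the $f$ of Theorem 1. Both methods are invariant under scaling, so we analyze the unscaled network.

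**Error convention.** We write $\alpha\approx\beta$ for $|\alpha-\beta|\le2^{O(d)}/K$, and $\alpha\lesssim\beta$ for $\alpha\le\beta+2^{O(d)}/K$. All implied constants are absolute and independent of $\kappa$. We infer a strict sign from such a relation only when there is a margin of at least $2^{-O(d)}$, which is valid once $\kappa$ is large. Our induction hypothesis will be exact and combinatorial, so errors do not accumulate over the iterations.

For a main arc $e$, define
$$\rho_e=1-c_ey_e/\sigma\le1.$$
Within a block, write $\rho_j=\rho_{h_j}$ and $\theta=7/8-\rho_{d+1}$.

Call all non-main arcs *small*. Their total capacity is at most $2^{O(d)}K^{-4}$, whereas $\sigma\ge K^{-3}$. Therefore $x(p_j)/\sigma\approx m_j-\rho_j$ and $x(q_j)/\sigma\approx m_j+\rho_j$. At every point of $B(f)$ this gives
$$\frac{\tau(h_j)}\sigma\approx2\rho_j,\qquad
\frac{\tau(g_j)}\sigma\approx\rho_j-\theta-j\mu,\qquad
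\frac{\tau(e_{jl})}\sigma\approx\rho_j+\rho_l+(l-j)\mu.\tag2$$
Also $\tau(h_*)=2\rho_{h_*}$.

## 4. Every start initializes one block

**Lemma 2.** *After one or two insertions, either method has generated a vertex $o$ for which one of the following holds.*

* ***Case 1.*** *The arc $h_*$ and all main arcs of Block 1 are empty in $o$. Every other generated vertex has $h_*$ full.*
* ***Case 2.*** *All main arcs are empty in $o$. Every other generated vertex has $h_*$ or a main arc of Block 1 full.*

*In Wolfe's method, $o$ is in the corral at that time. Each earlier iterate puts weight $\approx1$ on a single vertex.*

*Proof.* At a vertex, $\rho_e=1$ for an empty main arc and $\rho_e<-1$ for a full one. By (2), the start is not optimal, and the first inserted vertex has the opposite fill on every main arc. Name these two vertices $u,\bar u$ so that $h_*$ is empty in $u$. Their affine minimizer is $(1-\alpha)u+\alpha\bar u$, where
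$$\alpha=\frac{\langle u,u-\bar u\rangle}{\|u-\bar u\|^2}.$$

The denominator lies between $2K^{10}$ and $3K^{10}$. Expand the numerator by (1). The small arcs contribute at most $2^{O(d)}$ in absolute value. Each main arc contributes $c_e|\tau_e|$. This equals $2K^5$ for $h_*$ and is $O(K^8)$ for every other main arc. It is at least $2^{-O(d)}K^8$ for a main arc of Block 1 that is full in $u$.

Thus $0<\alpha\le2^{O(d)}K^{-2}$, and $x^1=(1-\alpha)u+\alpha\bar u$ in both methods. If all main arcs of Block 1 are empty in $u$, Case 1 holds with $o=u$.

Otherwise $\alpha\ge2^{-O(d)}K^{-2}$. At $x^1$ every main arc has fill at least $\alpha$, so $\rho_e\le1-2^{-O(d)}K<-1$. Hence $x^1$ is not optimal, and the next inserted vertex $o$ has all main arcs empty. This is Case 2. In Wolfe's method, $o$ is in the new corral by (W1). ∎

In Case 1, call Block 1 *active* and call $h_*$ a *guard arc*. In Case 2, call Block 2 active, and let the guard arcs be $h_*$ and the main arcs of Block 1. From now on, block notation refers to the active block unless stated otherwise.

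A vertex is *light* if some guard arc is full in it, and *heavy* otherwise. Its *label* is the set of $j$ for which $h_j$ is full. Thus $o$ is heavy and has empty label.

In a convex combination, the *mass* of a vertex is $W$ times its weight. Define
$$Y_j=Wy(h_j)=4^j(1-\rho_j),\qquad s_j=4^{-j}\rho_j\le4^{-j},\qquad s(L)=\sum_{j\in L}s_j.\tag3$$
So $Y_j$ is the total mass of the vertices whose label contains $j$.

The next lemma isolates the active block from the rest of the network.

**Lemma 3.** *Let $x$ be a convex combination of vertices with $\|x\|\le\|o\|$.*

*(a) The total mass of the light vertices is $\approx0$.*

*(b) If $u$ is heavy with label $L$, then $\langle x,o-u\rangle/(2\sigma^2W)\approx s(L)$.*

*(c) Suppose that $o$ has weight at least $1-2^{O(d)}/W$, that $\langle x,o\rangle=\|x\|^2$, and that the oracle returns a heavy vertex at $x$. Then the fill of that vertex outside the active block depends only on $o$ and on the case.*

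*Proof.* All coordinates of $o$ are $O(1)$. Hence $\|x\|$ and all tensions are $O(\sqrt d)$.

(a) A guard arc has $c_ey_e=1-\rho_e=O(\sqrt d)$ and $c_e\ge4^{-d-1}KW$. So $Wy_e\approx0$. Sum over the guard arcs.

(b) Apply (1) and divide by $2\sigma^2W$. By (2), the main arcs of the active block give $\approx s(L)$. Guard arcs contribute zero. Before division, the small arcs contribute at most $2^{O(d)}K^{-4}$ in absolute value, while $\sigma^2W\ge K^{-3}$. In Case 1 the main arcs of Block 2 contribute $O(\sqrt d)$, while $\sigma^2W=K^4$.

(c) The guard arcs are empty in the answer by assumption. All fills at $x$ are within $2^{O(d)}/W$ of those at $o$. The decoy arc has tension $(6-12y_e)\delta$, so its tension has the same sign at $x$ as at $o$. It remains to treat the inactive block.

In Case 1, the numbers $\rho_j$ of Block 2 at $x$ are $\approx$ their values at $o$, which are nonzero integers. At $o$, each right-hand side in (2) for Block 2 therefore has absolute value at least $\mu$. So every arc of Block 2 has the same nonzero sign of tension at $x$ as at $o$.

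In Case 2, expand $0=\langle x,o-x\rangle$ by (1). The small arcs contribute $\approx0$. A main arc of Block 2 contributes
$$c_ey_e\tau_e\approx2\sigma^2\rho_e(1-\rho_e)\le\sigma^2/2\approx0.$$
A guard arc has $\tau_e\le0$, because the oracle left it empty. It contributes $(1-\rho_e)\tau_e\le0$. Since the total is zero, each guard contribution is $\approx0$. As $\rho_e\lesssim0$ for guard arcs, it follows that $\tau_e\approx0$ and $\rho_e\approx0$ for each of them. By (2), the answer has all comparators of Block 1 full and all triggers of Block 1 empty. ∎

## 5. The counter

### Labels and frames

We will show that the heavy vertices generated after $o$ have the following labels, in this order:

* the *initial labels* $I_j=\{j,j+1,\dots,d+1\}$, for $j=0,\dots,d$;
* the $2^d$ *counter labels* $T\cup\{d+1\}$ with $T\subseteq\{0,\dots,d-1\}$, in decreasing order of $\sum_{j\in T}2^j$.

The whole list is in decreasing order of the *value* $\sum_{j\in v}2^j$ of a label $v$.

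Fix a label $v$ in the list. Let $k$ be the largest index in $\{0,\dots,d+1\}$ missing from $v$, with $k=-1$ for $v=I_0$. So either $v$ is the initial label $I_{k+1}$, or $v$ is a counter label and $k=d$. Both $v$ and all earlier labels contain $k+1,\dots,d+1$. All earlier labels have minimum at most $k$.

For $0\le j\le k$, let $L_j$ be the last label before $v$ with minimum $j$. We call $L_0,\dots,L_k$ the *frame* of $v$. We classify the indices $0,\dots,k$ as follows.

* If $v$ is initial, then $k$ is *fresh* and all smaller indices are *stale*.
* If $v$ is a counter label, then $j$ is fresh if $j\notin v$ and stale if $j\in v$.

Write $v_{>j}=\{l\in v:l>j\}$.

**Lemma 4.**

*(a) If $j$ is fresh, then $L_j=v_{>j}\cup\{j\}$.*

*(b) If $j$ is stale, then $L_j\setminus\{j\}=L_{j'}$ for some $j'$ with $j<j'\le k$.*

*(c) Every element of $v$ that is at most $k$ is stale. If $\min v\le k$, then every index below $\min v$ is fresh.*

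*(d) Every label before $v$ contains a fresh index.*

*Proof.* If $v$ is initial, then $L_j=I_j$ and all claims are immediate. Let $v$ be a counter label. Part (c) follows from the definition. For (d), take the largest index at which the earlier label differs from $v$.

For (a), the set $v_{>j}\cup\{j\}$ is in the list. Among sets with minimum $j$, it has the least value exceeding that of $v$.

For (b), let $l$ be the least index above $j$ that is missing from $v$. If $l<d$, binary addition gives $L_j=v_{>l}\cup\{l,j\}=L_l\cup\{j\}$. If $l=d$, every counter label with minimum at least $j$ is a subset of $v$, and so does not precede $v$. Then $L_j=I_j$ and $L_{j+1}=I_{j+1}$. ∎

### The induction hypothesis

A run is *at stage $v$* if the heavy vertices generated so far are $o$ and exactly one vertex for each label before $v$, and the conditions below hold. We identify the latter vertices with their labels.

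* **(S1)** Outside the active block, these vertices all have the fill given by Lemma 3(c).
* **(S2)** In the vertex $I_j$, all triggers are full except $g_{j-1}$, which is empty. There is no exception for $j=0$.
* **(S3)** In a vertex with counter label $L$, all triggers are empty, and $e_{jl}$ is full exactly when $j,l\in L$.
* **(S4)** For Wolfe's method only: the heavy members of the corral are exactly $o,L_0,\dots,L_k$.

By Lemma 2, every run reaches stage $I_0$.

### Estimates for the weights

A *listed vertex* is a heavy vertex whose label is in the list. Its *minimum* is that of its label. A convex combination $x$ of $o$, light vertices and listed vertices is *admissible* if $\|x\|\le\|o\|$. In both methods, every iterate at a stage is admissible.

**Lemma 5.** *Let $x$ be admissible.*

*(a) If $s(L)\gtrsim0$ for some label $L$ in the list, then the vertices other than $o$ have total mass at most $2^{O(d)}$.*

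*For (b) and (c), assume that $\rho_j\gtrsim-1/3$ for all $j\le k$.*

*(b) If $j\le k$ and $\rho_j\lesssim0$, then some listed vertex with minimum $j$ has positive weight.*

*(c) If all listed vertices in the combination have minimum at most $k$, then $Y_l\lesssim\frac49\,4^{k+1}$ for all $l>k$.*

*Proof.* The light mass is $\approx0$ by Lemma 3(a).

(a) Every label in the list contains $d+1$. By (3), $s(L)\gtrsim0$ gives $s_{d+1}\gtrsim-4/3$. Hence $Y_{d+1}\le2^{O(d)}$, and this bounds the mass of all listed vertices.

(b), (c) For $j\le k+1$, the listed vertices with minimum below $j$ have total mass at most
$$\sum_{l<j}Y_l\lesssim\frac43\sum_{l<j}4^l\le\frac49\,4^j.$$
Taking $j=k+1$ proves (c). In (b) we have $Y_j\gtrsim4^j$, and a label containing $j$ has minimum at most $j$. So some mass lies on a listed vertex with minimum exactly $j$. ∎

Put $\gamma=\sum_{l>k}s_l$. Call an admissible point *regular* for $v$ if
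$$\rho_j\approx0\ \ (j\text{ stale}),\qquad
\rho_j\approx-4^j\gamma\ \ (j\text{ fresh}),\qquad
Y_l\lesssim\tfrac49\,4^{k+1}\ \ (l>k).\tag4$$
By (3) and Lemma 4(c), a regular point satisfies
$$\begin{gathered}
\tfrac59\lesssim\rho_l\le1\quad(l>k),\qquad
\tfrac5{36}\,4^{-k}\lesssim\gamma\le\tfrac13\,4^{-k},\qquad s(v)\approx\gamma,\\
-\tfrac13\lesssim\rho_j\lesssim-\tfrac5{36}\,4^{j-k}\quad(j\text{ fresh}).
\end{gathered}\tag5$$
Lemma 5(a) and (b) now give the following.

**(R)** *At a regular point, $o$ has weight at least $1-2^{O(d)}/W>0$. For each $j\le k$, some listed vertex with minimum $j$ has positive weight.*

## 6. The oracle must advance the counter

**Lemma 6.** *Suppose either method is at stage $v$ and its iterate $x$ is regular. Then $x$ is not optimal, and every oracle answer has label $v$. If the answer is heavy, it satisfies the applicable conditions among (S1)–(S3).*

*Proof.* By (2) and (5), $h_l$ has positive tension for $l>k$, and $h_j$ has negative tension for fresh $j$. Since $y(h_{d+1})<1$, the point $x$ is not optimal. By (R), $o$ has positive weight, so $\langle x,o\rangle=\|x\|^2$. Lemma 3(c) then gives (S1) for a heavy answer.

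**Triggers and comparators.** By (3), $\theta=4^{-d-1}Y_{d+1}-1/8$.

Suppose $v$ is initial. Then $k\le d-1$, so (4) gives
$$-\tfrac18\le\theta\lesssim\tfrac19-\tfrac18=-\tfrac1{72}.\tag6$$
For a trigger $g_j$ with $j\ne k$ we have $\rho_j\gtrsim0$, so $\tau(g_j)/\sigma\gtrsim\frac1{72}-\frac1{256}>0$. If $k\ge0$, then $\tau(g_k)/\sigma\lesssim-\frac5{36}+\frac18<0$. This proves (S2).

Suppose $v$ is a counter label. Then $d$ is fresh, and every label in the list contains $d+1$. Thus $Y_{d+1}\gtrsim Y_d\gtrsim4^d$, which gives
$$\theta\gtrsim\tfrac18.\tag7$$
Since $\rho_j\lesssim0$ for all $j\le d$, all triggers have negative tension. If $j,l\in v$, then $\tau(e_{jl})/\sigma\approx(l-j)\mu>0$. Otherwise one of $j,l$ is fresh, and
$$\tau(e_{jl})/\sigma\lesssim-\tfrac5{36}\,4^{-d}+d\mu<0.$$
This proves (S3).

**Stale main arcs.** Fix a stale index $j$. We must show that $\tau(h_j)<0$ if $v$ is initial, and that $\tau(h_j)>0$ if $v$ is a counter label. The estimate (2) is too coarse for this, so we use an exact identity.

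We first find generated listed vertices $G,H$ with $\min G=j$ and $H=G\setminus\{j\}$ such that
$$\langle x,H-G\rangle\ge0,\quad\text{with equality if $v$ is initial.}\tag8$$

For Wolfe's method take $G=L_j$. By Lemma 4(b) and (S4), both $G$ and $H$ are in the corral, so equality holds.

For FCFW, use (R) to choose $G$ of positive weight with minimum $j$. If $G=I_j$, then $H=I_{j+1}$ precedes $v$, because $j<k$. If $G$ is a counter label, then so is $v$, and $j\in v$. The largest index at which $G$ and $v$ differ lies in $G\setminus v$, so it exceeds $j$, and again $H$ precedes $v$. Thus $H$ has been generated, and the inequality in (8) holds. If $v$ is initial, then $I_{j+1}$ is the only generated listed vertex with minimum $j+1$. It has positive weight by (R), which gives equality.

By (S1), $G$ and $H$ have the same fill outside the active block. So (1) gives exactly
$$\langle x,H-G\rangle=c(h_j)\tau(h_j)+R,\qquad
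R=\sum_e c_e\tau_e\big(y_e(G)-y_e(H)\big),$$
where the sum is over the triggers and comparators of the active block. By (8), it suffices to prove $R>0$ when $v$ is initial and $R<0$ when $v$ is a counter label.

*Suppose $G=I_j$ and $H=I_{j+1}$.* By (S2), the trigger terms of $R$ are
$$c(g_j)\tau(g_j)-c(g_{j-1})\tau(g_{j-1}),$$
with the second term absent if $j=0$. The comparator terms total $O(d^2\sigma\delta)$. Using (2) and $\rho_j\approx0$, we get
$$\frac{R}{\sigma4^jK\delta}\approx
\begin{cases}-\theta,&j=0,\\[2pt]
-\frac34\theta-\frac14\rho_{j-1}-\frac{3j+1}4\mu,&j\ge1.\end{cases}$$
For $j=0$, (6) and (7) give the required signs. Let $j\ge1$. If $v$ is initial, then $\rho_{j-1}\approx0$, and by (6) the expression is $\gtrsim\frac1{96}-\frac1{256}>0$. If $v$ is a counter label, then by (5) and (7) it is $\lesssim-\frac3{32}+\frac1{12}<0$.

*Suppose $G$ is a counter label.* Then so are $H$ and $v$. By (S3) and (2),
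$$\frac R{\sigma\delta}\approx\sum_{l\in H,\ l<d}\big(\rho_l+(l-j)\mu\big).$$
Every $\rho_l$ in this sum is $\lesssim0$. By Lemma 4(d), $H$ contains a fresh index, and this index is below $d$ because $d\notin H$. So the sum is
$$\lesssim-\tfrac5{36}\,4^{-d}+d^2\mu\le\big(-\tfrac5{36}+\tfrac1{16}\big)4^{-d}<0.\qquad\blacksquare$$

## 7. Wolfe's method visits every stage

The next lemma controls deletions, whatever light vertices are present.

**Lemma 7.** *Let $i=\min v$. Let $z$ be an admissible combination whose listed vertices are among $L_0,\dots,L_k$ and possibly one vertex with label $v$. Evaluate all quantities at $z$.*

*(a) Suppose $s(L_j)\approx0$ for all $j\le k$, and either $i\le k$ or the vertex with label $v$ is absent. Then $z$ is regular.*

*(b) Suppose $s(L_j)\approx0$ for all $j\le k$ with $j\ne i$, and $s(v)\gtrsim0$. Then $o$ and all these $L_j$ have positive weight.*

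*Proof.* (a) Lemma 4(b) gives $s_j\approx0$ for stale $j$. For fresh $j$, Lemma 4(a) and (c) then give $s_j\approx-s(v_{>j})\approx-\gamma$. Since $\gamma\le4^{-k}/3$ by (3), we have $\rho_j\gtrsim-1/3$ for all $j\le k$. Lemma 5(c) supplies the last condition in (4).

(b) The vertex $o$ has positive weight by Lemma 5(a).

Let $j\ne i$ be stale. By Lemma 4(c), either $i=k+1$ or $j>i$. In both cases the index $j'$ of Lemma 4(b) differs from $i$, so $s_j\approx0$. For fresh $j$ we have $j\ne i$ and $s_j\approx-s(v_{>j})$. Finally, if $i\le k$, then
$$s_i=s(v)-s(v_{>i})\gtrsim-s(v_{>i}).$$
By (3), $s(v_{>j})\le4^{-j}/3$ for every $j$. Hence $\rho_j\gtrsim-1/3$ for all $j\le k$.

Next we show that $\rho_j\lesssim0$ for fresh $j$. If $j<i$, then $s(v_{>j})=s(v)\gtrsim0$, as required. If $j>i$, then $i\le k$. Lemma 5(c) then gives $\rho_l\gtrsim5/9$ for all $l>k$, so $\gamma>0$. The elements of $v_{>j}$ that are at most $k$ are stale and differ from $i$. Hence $s(v_{>j})\approx\gamma>0$, as required.

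So $\rho_j\lesssim0$ for every $j\le k$ with $j\ne i$, and Lemma 5(b) applies to each such $j$. The only listed vertex present with minimum $j$ is $L_j$. ∎

**Proposition 8.** *Every run of Wolfe's method reaches every stage in order, and all its iterates at these stages are regular.*

*Proof.* Suppose the run is at stage $v$, and let $i=\min v$. By (S4), the iterate is orthogonal to each $o-L_j$. It is therefore regular, by Lemmas 3(b) and 7(a). By Lemma 6, the method inserts a vertex $a$ with label $v$. By (W1), all current points in this major cycle are admissible.

*Suppose $a$ is light.* Assume that one of $o,L_0,\dots,L_k$ is deleted, and let $z$ be the current point at the first such deletion. By (W2) and Lemmas 3(b) and 7(a), $z$ is regular. By (R), all of $o,L_0,\dots,L_k$ have positive weight at $z$, a contradiction. So the run remains at stage $v$.

*Suppose $a$ is heavy.* Assume that $o$ or some $L_j$ with $j\ne i$ is deleted. At the first such deletion, (W2) and Lemma 3(b) give the hypotheses of Lemma 7(b). So the deleted vertex has positive weight, again a contradiction. By (W1), $a$ also survives.

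If $i\le k$, then $L_i$ must be deleted. Otherwise the new iterate would have $s(L_j)\approx0$ for all $j\le k$, and also $s(v)\approx0$. By Lemma 7(a) it would be regular for $v$, and then $s(v)\approx0$ would contradict (5).

Thus $a$ replaces $L_i$ if $i\le k$, and is added to the frame if $i=k+1$. The result is the frame of the next label, if there is one. Together with Lemma 6, this shows that the run is at the next stage.

The method is finite and cannot stop at a stage. So every stage ends with the insertion of a heavy vertex. ∎

## 8. FCFW visits every stage

In this section we obtain (4) with error $2^{O(d)}K^{-1/2}$ instead of $2^{O(d)}K^{-1}$. The derivations of (5), (R) and Lemma 6 remain valid with this larger error, since all their margins are at least $2^{-O(d)}$.

**Proposition 9.** *Every run of FCFW reaches every stage in order, and all its iterates at these stages are regular with this larger error.*

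*Proof.* Let $x$ be an FCFW iterate at stage $v$. We first claim that the vertices other than $o$ have total mass at most $2^{O(d)}$. If no listed vertex has positive weight, this is Lemma 3(a). If a listed vertex $L$ has positive weight, then $\langle x,o-L\rangle\ge0$, and Lemmas 3(b) and 5(a) apply.

In particular, $o$ has positive weight, and all $|Y_j|$ and $|s_j|$ are at most $2^{O(d)}$. Optimality over the generated vertices and Lemma 3(b) give
$$s(L)\lesssim0\ \text{ for every label $L$ before $v$},\qquad s(L)\approx0\ \text{ if $L$ has positive weight}.\tag9$$

By Proposition 8, some run of Wolfe's method has a regular iterate at stage $v$. Denote its quantities by $\rho^*,s^*,Y^*,\gamma^*$. This iterate also satisfies (9). The second relation follows from (S4) and Lemma 3(b). For the first, (4) and Lemma 4(d) give
$$s^*(L)\approx\gamma^*\big(1-\#\{\text{fresh indices in }L\}\big)\lesssim0.$$

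Up to light mass $\approx0$, each of the vectors $Y,Y^*$ is a sum of indicator vectors of labels before $v$, weighted by their masses. In each case these masses total at most $2^{O(d)}$. So (9) gives
$$\langle s,Y\rangle\approx0,\quad \langle s^*,Y^*\rangle\approx0,\quad
\langle s,Y^*\rangle\lesssim0,\quad \langle s^*,Y\rangle\lesssim0.$$
By (3),
$$\sum_j(\rho_j-\rho_j^*)^2=\langle s-s^*,\,Y^*-Y\rangle\le2^{O(d)}/K.$$
Hence $x$ satisfies (4) with error $2^{O(d)}K^{-1/2}$.

By Lemma 6, the run does not stop. A light answer leaves it at stage $v$, and a heavy answer takes it to the next stage, if there is one. Since FCFW is finite, it reaches every stage. ∎

## 9. Proof of Theorem 1

There are $d+1+2^d$ stages, and each contains at least one insertion. Propositions 8 and 9 therefore prove part 1.

Let $t\le2^d$ and $x=x^t$. This iterate either precedes stage $I_0$ or belongs to a stage. By Lemma 2 or (R), it puts weight $\approx1$ on a single vertex. So the fill $y$ of the decoy arc is $\approx0$ or $\approx1$. The decoy coordinates of $x$ are
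$$\big((-2+6y)\delta,\ (4-6y)\delta,\ -\delta\big).$$
Hence some $r\in\{r_1,r_2\}$ has $x_r<-\frac32\delta<x_{r_3}$.

The function $f$ is the sum of its restrictions to $\{r_1,r_2\}$, to $\{r_3\}$ and to the remaining nodes. Moreover,
$$f(\{r_1\})=f(\{r_2\})=4\delta,\qquad f(\{r_1,r_2\})=2\delta,\qquad f(\{r_3\})=-\delta.$$
So every minimizer $S$ contains $r_3$ and neither $r_1$ nor $r_2$. But in a nondecreasing ordering of the coordinates of $x$, every initial segment containing $r_3$ also contains $r$. This proves part 2.

For a minimizer $S$,
$$\sum_p\min\{x_p,0\}\le x(S)+x_r<f(S)-\tfrac32\delta.$$
Scaling by $K^5=1/\delta$ proves part 3. ∎

**Remark (start at the vertex of least norm).** Block 2 serves only to handle arbitrary starts. If it is omitted, a vertex of least norm has all main arcs empty, so a run from that vertex is in Case 1. The same proof then gives Theorem 1 for that start with $n=2d+9$. This is a lower bound of $\Omega(2^{n/2})$ under the initial rule used in [2].
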